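\documentclass{amsart}
\usepackage{amsfonts,amssymb}

\newcommand{\IR}{\mathbb R}
\newcommand{\IZ}{\mathbb Z}
\newcommand{\w}{\omega}
\newcommand{\RR}{\mathcal R}
\newcommand{\BB}{\mathcal B}
\newcommand{\CC}{\mathcal C}
\newcommand{\GG}{\mathcal G}
\newcommand{\QQ}{\mathcal Q}
\newcommand{\VV}{\mathcal V}
\newcommand{\supp}{\operatorname{supp}}
\newcommand{\reg}{\operatorname{reg}}
\newcommand{\var}{\operatorname{var}}
\newcommand{\cl}{\operatorname{cl}}
\newcommand{\bd}{\operatorname{bd}}
\newcommand{\tint}{\operatorname{int}}
\newcommand{\sgn}{\operatorname{sgn}}
\newcommand{\Diff}{\operatorname{Diff}}
\newcommand{\GL}{\operatorname{GL}}
\newcommand{\id}{\mathrm{id}}

\newtheorem{theo}{Theorem}
\newtheorem*{prob}{Problem}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
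\newtheorem{remark}[theorem]{Remark}
\newtheorem{assumption}[theorem]{Assumption}

\title[Groups of germs]
{Isomorphisms between groups of germs of homeomorphisms and diffeomorphisms}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
For an open smooth manifold $M$, let $\QQ^r(M)$ be the group of
$C^r$-diffeomorphisms of $M$ (homeomorphisms if $r=0$) modulo those with
compact support. We prove that every abstract isomorphism
$\QQ^r(M)\to\QQ^s(N)$ is induced by a $C^r$-diffeomorphism between
neighborhoods of infinity, and that $r=s$. No set-theoretic hypothesis is
needed. We also treat the group $G^r_n$ of germs of $C^r$-diffeomorphisms
of $(\IR^n,0)$. This group determines $n$ and $r$, and all of its
automorphisms are inner when $r=0,2,3,\dots,\infty$. The group $G^1_n$ has
continuum many outer automorphism classes, and its automorphisms are exactly
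the conjugations by certain regularly varying germs.
\end{abstract}

\maketitle

\section{Introduction}

The subject of this paper is groups of germs of homeomorphisms and
diffeomorphisms, taken at a point of $\IR^n$ or at infinity of a non-compact
manifold. We determine all isomorphisms between them.

An {\em open manifold} means a $\sigma$-compact smooth manifold without
boundary and without compact components. For open manifolds $M$ and $N$,
a {\em germ at infinity} from $M$ to $N$ is represented by a homeomorphism
$h:M\setminus K\to N\setminus L$, where $K$ and $L$ are compact, such that
$h(x)\to\infty$ if and only if $x\to\infty$. Two representatives are
identified when they agree outside a compact set. The germs from $M$ to
itself form a group $\GG(M)$. For $r\in\{0\}\cup[1,\infty]$, let $\GG^r(M)$
be the subgroup of germs of $C^r$-diffeomorphisms. Here non-integral values
of $r$ refer to local H\"older classes, and a $C^0$-diffeomorphism is a
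homeomorphism. Two diffeomorphisms of $M$ have the same germ exactly when
they differ by one with compact support, so
$$\QQ^r(M)=\Diff^r(M)/\Diff^r_c(M)\subset\GG^r(M).$$

Whittaker \cite{Wh} showed that a compact manifold is determined by its
abstract homeomorphism group. By Filipkiewicz \cite{Fil} (cf.\ \cite{Tak}),
any isomorphism $\Diff^r(M)\to\Diff^s(N)$, for integral or infinite
$r,s\ge1$, forces $r=s$ and is the conjugation by a $C^r$-diffeomorphism.
Rubin \cite{Ru1}, \cite{Ru2} developed a general theory of such
reconstructions. These arguments locate points by means of elements with
small compact support, and such elements become trivial when we pass to germs.

\begin{prob}
Does the Whittaker--Filipkiewicz theorem hold for groups of germs?
That is, does every isomorphism between two of them come from a germ of a
homeomorphism, and is this germ as smooth as the groups are?
\end{prob}

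The normal subgroups of these groups have been studied in \cite{Sch} and in
the appendix of \cite{Mann}. On their isomorphisms, the closest results that
we know concern sets, chains and power series. Alperin, Covington and
Macpherson \cite{ACM} found the automorphisms of the symmetric group of a
countable set modulo finitary permutations. Giraudet and Truss \cite{GT}
recovered the tail of a doubly homogeneous chain of countable cofinality, such
as $\IR$, from the germs of its order automorphisms. Cerveau and D\'eserti
\cite{CD} treated automorphisms of groups of formal diffeomorphisms. As far as
we know, the problem has remained open for homeomorphisms in dimension at
least $2$ and for diffeomorphisms in every dimension.

The difficulty is partly set-theoretic. A group of germs acts on the
\v Cech--Stone remainder of $M$, and under the Continuum Hypothesis this
remainder has many homeomorphisms which come from no germ \cite{Vi}.
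Nevertheless the first question has a positive answer in ZFC. We obtain it
for all {\em rich} groups of germs, which are, roughly, those containing the
time-one maps of all sufficiently slow vector fields
(Definition~\ref{d_rich}).

\begin{theo}\label{thm_main}
Let $M$ and $N$ be open manifolds, and let $G\subset\GG(M)$ and
$H\subset\GG(N)$ be rich subgroups. For every isomorphism $\Phi:G\to H$ there
is a unique germ at infinity $h$ from $M$ to $N$ such that
$\Phi(g)=hgh^{-1}$ for all $g\in G$.
\end{theo}

No tameness of the ends is assumed. The exclusion of compact components
cannot be dropped (Remark~\ref{rem_CH}).

\begin{theo}\label{thm_infinity}
Let $M$ and $N$ be open manifolds and $r,s\in\{0\}\cup[1,\infty]$.
If $\Phi:\QQ^r(M)\to\QQ^s(N)$ is an isomorphism, then $r=s$ and $\Phi$ is the
conjugation by the germ at infinity of a $C^r$-diffeomorphism.
The same is true for isomorphisms $\GG^r(M)\to\GG^s(N)$.
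\end{theo}

For example, $\QQ^0$ distinguishes $\IR^3$ from the Whitehead manifold, and
$\QQ^\infty$ distinguishes $\IR^4$ from every exotic $\IR^4$ with a
non-standard end.

Next let $G^r_n$ be the group of germs at $0$ of $C^r$-diffeomorphisms of
$(\IR^n,0)$. Here Theorem~\ref{thm_main} applies again, but the smoothness of
the conjugacy at the origin is a separate matter, and it fails for $r=1$.
Write $t^{[\beta]}=\sgn(t)|t|^\beta$. Let $\VV_n$ be the set of $h\in G^0_n$
which are $C^1$-diffeomorphisms away from $0$ and whose rescalings
$$h_t(x)=h(tx)/|h(te_1)|$$
converge as $t\downarrow0$, in the $C^1$-sense on compact subsets of
$\IR^n\setminus\{0\}$, to a map $L$ of the following form:
$L\in\GL_n(\IR)$ if $n\ge2$, and $L(x)=\pm x^{[\beta]}$ with $\beta>0$ if $n=1$.

\begin{theo}\label{thm_point}
Let $n,m\ge1$ and $r,s\in\{0\}\cup[1,\infty]$.
\begin{enumerate}
\item If $G^r_n$ and $G^s_m$, or their orientation-preserving subgroups,
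are isomorphic, then $n=m$ and $r=s$.
\item For $r=0,2,3,\dots,\infty$, every automorphism of $G^r_n$ is inner.
\item The automorphisms of $G^1_n$ are exactly the conjugations by elements of
$\VV_n$. The outer automorphism group $\VV_n/G^1_n$ has the cardinality of
the continuum.
\end{enumerate}
\end{theo}

The sections are arranged as follows. Section~\ref{s_RO} deals with regular
open sets modulo bounded ones. Its main point is that an isomorphism of such
quotient algebras can be lifted on the sets invariant under a map which pushes
points to infinity. In Section~\ref{s_rich} we introduce rich groups and pass
from $\Phi$ to an isomorphism of the quotient algebras. In
Section~\ref{s_lift} we lift this isomorphism globally and prove
Theorem~\ref{thm_main}. Theorems~\ref{thm_infinity} and \ref{thm_point} are
derived in Section~\ref{s_appl}.

\section{Regular open sets and liftings}\label{s_RO}

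From now on $M$ and $N$ are open manifolds, and $\w$ is the set of
non-negative integers. A subset of a manifold is {\em bounded} if its closure
is compact, and {\em cobounded} if its complement is bounded.
We write $\reg A=\tint\cl A$. We fix compact regular closed sets
$L_k\subset N$ $(k\in\w)$ with $L_0=\emptyset$, $L_k\subset\tint L_{k+1}$
and $\bigcup_kL_k=N$.

Let $\RR(M)$ be the complete Boolean algebra of regular open subsets of $M$,
with
$$U\wedge V=U\cap V,\qquad \textstyle\bigvee_iU_i=\reg\bigcup_iU_i,\qquad
-U=M\setminus\cl U.$$
It has no uncountable disjoint family. For $U\in\RR(M)$ we identify $\RR(U)$
with $\{V\in\RR(M):V\subset U\}$. Any union of components of $U$ belongs to
$\RR(U)$. For a sequence $(U_j)_{j\in\w}$ in $\RR(M)$ and $J\subset\w$, we put
$U_J=\bigvee_{j\in J}U_j$.

Let $\BB(M)$ be the quotient of $\RR(M)$ by the ideal of bounded sets. It is
atomless. The class of $U$ is denoted by $[U]$, and $[U]=[V]$ if and only if
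$U$ and $V$ agree outside a compact set. A germ $g$ represented on $W$ acts by
$g[U]=[\reg g(U\cap W)]$. A superscript, as in $\RR(M)^T$ or $\BB(M)^T$,
indicates the subalgebra of invariant elements.

\begin{definition}
(1) Let $\theta:\BB(M)\to\BB(N)$ be an isomorphism, and let
$\mathcal A\subset\RR(M)$ be closed under binary meets and arbitrary joins.
A {\em lifting} of $\theta$ on $\mathcal A$ is a map
$\psi:\mathcal A\to\RR(N)$ which preserves $\emptyset$, binary meets and
arbitrary joins, and satisfies $[\psi(V)]=\theta[V]$ for all $V\in\mathcal A$.

(2) A homeomorphism $T$ of $M$ is {\em escaping} if the quotient map
$\RR(M)^T\to\BB(M)^T$ is bijective.
\end{definition}

We shall use the next theorem twice.

\begin{theorem}[Koppelberg \cite{Ko}]\label{t_Ko}
If a complete Boolean algebra is the union of an increasing sequence of
subalgebras, then it is equal to one of them.
\end{theorem}

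\begin{lemma}\label{l_escape}
Let $\theta:\BB(M)\to\BB(N)$ be an isomorphism and $T$ an escaping
homeomorphism of $M$. If $\theta T=S\theta$ for some $S\in\GG(N)$,
then $\theta$ has a lifting on $\RR(M)^T$.
\end{lemma}

\begin{proof}
We have $\BB(N)^S\cong\BB(M)^T\cong\RR(M)^T$. Hence $\BB(N)^S$ is a complete
Boolean algebra without uncountable disjoint families.
Fix a representative of $S$. For all $k$ so large that $W_k=N\setminus L_k$
lies in its domain, put
$$\CC_k=\{V\in\RR(N):W_k\cap V=W_k\cap S^{-1}(V)\}.$$
Both sides of this equation are homomorphisms $\RR(N)\to\RR(W_k)$ which
preserve all joins. Thus $\CC_k$ is a subalgebra closed under the joins of
$\RR(N)$. The images of the $\CC_k$ in $\BB(N)$ increase and their union is
$\BB(N)^S$. By Theorem~\ref{t_Ko}, some $\CC=\CC_k$ is mapped onto $\BB(N)^S$.

Let $B_m\in\CC$ be the join of all members of $\CC$ contained in $L_m$.
Then $B_m\subset L_m$. We claim that $B=\bigvee_mB_m$ is bounded.
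Otherwise there are $m_0<m_1<\cdots$ such that
$C_i=B_{m_{i+1}}-B_{m_i}\not\subset L_i$. The $C_i$ are disjoint, and
$C_J\in\CC$ is bounded exactly when $J$ is finite. An uncountable almost
disjoint family of infinite sets $J$ now gives an uncountable disjoint family
in $\BB(N)^S$, which is impossible.

So $B$ is the largest bounded member of $\CC$, and the quotient map sends
$\CC'=\{V\in\CC:V\cap B=\emptyset\}$ isomorphically onto $\BB(N)^S$.
The resulting isomorphism $\RR(M)^T\to\CC'$ preserves all joins. These joins
are computed in $\RR(M)$ and $\RR(N)$, so it is a lifting.
\end{proof}

\begin{lemma}\label{l_unique}
If $\alpha$ and $\beta$ are liftings on $\RR(M)$ of the same isomorphism
$\BB(M)\to\BB(N)$, then there is $k$ such that
$\alpha(V)\setminus L_k=\beta(V)\setminus L_k$ for all $V\in\RR(M)$.
\end{lemma}

\begin{proof}
Suppose not. Since $\alpha(M)$ and $\beta(M)$ are cobounded, for each $k$
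there are disjoint $V,V'\in\RR(M)$ with
$\alpha(V)\cap\beta(V')\not\subset L_k$. We can take $V$ and $V'$ bounded,
because $\alpha$ and $\beta$ preserve joins. We can also take them disjoint
from a given bounded $O\in\RR(M)$: increase $k$ until
$\alpha(O)\cup\beta(O)\subset L_k$, and subtract $O$.
By induction we get pairwise disjoint sets $V_0,V_0',V_1,V_1',\dots$ with
$\alpha(V_k)\cap\beta(V_k')\not\subset L_k$. Then
$\alpha(V_\w)\cap\beta(-V_\w)$ is unbounded, although its class is zero.
\end{proof}

\section{Rich groups of germs}\label{s_rich}

\subsection{Definition and examples}

All vector fields are smooth, and $\exp X$ is the time-one map of $X$.
The following condition is a form of closure under infinite products of
elements with discrete supports. An axiom of that kind for transformation
groups appears in \cite{BMSY}.

\begin{definition}\label{d_rich}
A subgroup $G\subset\GG(M)$ is {\em rich} if it has the following property.
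For any vector fields $X_i$ $(i\in\w)$ whose supports are compact and form a
locally finite family, there are $\varepsilon_i>0$ such that, whenever
$|t_i|\le\varepsilon_i$ for all $i$, the field $X=\sum_it_iX_i$ is complete
and the germ of $\exp X$ lies in $G$.
\end{definition}

\begin{remark}\label{r_rich}
(1) The groups $\QQ^r(M)$ and $\GG^r(M)$ are rich. It suffices to take
$\varepsilon_i|X_i|\le2^{-i}$ for a complete Riemannian metric.

(2) The inversion $x\mapsto x/|x|^2$ identifies $G^0_n$ with $\GG(\IR^n)$ and
$G^r_n$ with a subgroup of $\GG^r(\IR^n)$. The group $G^r_n$ and its
orientation-preserving subgroup are rich. Indeed, regard the $X_i$ as fields on
$S^n=\IR^n\cup\{\infty\}$ and take $\varepsilon_i\|X_i\|_{C^i}\le2^{-i}$.
Then $X$ is smooth on $S^n$ and vanishes at $\infty$.

(3) A proper subgroup of $\IR$ omits arbitrarily small numbers. Hence, if $G$
is rich, the $X_i$ are as above and $\Lambda_i\subsetneq\IR$ are subgroups,
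there are $t_i\notin\Lambda_i$ such that the germ of
$\exp\sum_{i\in J}t_iX_i$ lies in $G$ for every $J\subset\w$.
\end{remark}

\begin{assumption}
Until the end of Section~\ref{s_lift}, $G\subset\GG(M)$ and $H\subset\GG(N)$
are rich and $\Phi:G\to H$ is an isomorphism.
\end{assumption}

\subsection{Supports and pieces}

For an automorphism $g$ of a complete Boolean algebra $B$, put
$\var(g)=\bigvee\{b:gb\wedge b=0\}$. A group of automorphisms of $B$ is
{\em locally moving} if each $b\ne0$ dominates $\var(g)$ for some $g\ne1$ in
the group.

\begin{theorem}[{Rubin \cite[Corollary 2.10]{Ru2}}]\label{t_Ru1}
Every isomorphism between locally moving groups of automorphisms of complete
atomless Boolean algebras is the conjugation by an isomorphism of the algebras.
\end{theorem}

For $g\in\GG(M)$, let $\supp g=[\reg\{x:g(x)\ne x\}]\in\BB(M)$.

\begin{proposition}\label{p_theta}
The group $\GG(M)$ acts faithfully on $\BB(M)$, and every element of $\BB(M)$
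is the support of an element of $G$. There is an isomorphism
$\theta:\BB(M)\to\BB(N)$ such that $\theta g=\Phi(g)\theta$ and
$\theta(\supp g)=\supp\Phi(g)$ for all $g\in G$.
\end{proposition}

\begin{proof}
A germ $g$ fixes all elements disjoint from $\supp g$. If
$0\ne[U]\le\supp g$, we can choose small balls $O_i\subset U$ tending to
infinity such that all the sets $O_i$ and $g(O_j)$ are disjoint. Then
$g[O_\w]\wedge[O_\w]=0$. Thus the action is faithful, and $\var(g)=\supp g$ in
the completion of $\BB(M)$.

Given $U\in\RR(M)$, take a locally finite cover of $M$ by open balls $B_i$,
each relatively compact in a chart, and put
$P_i=U\cap B_i\setminus\bigcup_{j<i}\cl B_j$. These sets are disjoint and
their union is dense in $U$. In the $i$-th chart let
$X_i=\varphi_i\,\partial/\partial x_1$, where $\varphi_i\ge0$ is smooth and
positive exactly on $P_i$. Then $\exp\sum_i\varepsilon_iX_i$ moves exactly the
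points of $\bigcup_iP_i$, so its support is $[U]$.

Hence Theorem~\ref{t_Ru1} applies to the completions of $\BB(M)$ and $\BB(N)$.
The isomorphism that it provides sends $\supp g$ to $\supp\Phi(g)$, so it maps
$\BB(M)$ onto $\BB(N)$.
\end{proof}

We fix this $\theta$. For $V\subset U$ in $\RR(M)$, we call $[V]$ a
{\em piece} of $[U]$ if $U\cap\bd V$ is bounded. This depends only on the two
classes.

\begin{lemma}\label{l_piece}
An element $v$ is a piece of $u$ if and only if $\theta v$ is a piece of
$\theta u$.
\end{lemma}

\begin{proof}
Let $v=[V]$, $u=[U]$, $\theta v=[V']$ and $\theta u=[U']$, with $V\subset U$
and $V'\subset U'$. By symmetry, it is enough to exclude the case where
$U\cap\bd V$ is unbounded and $U'\cap\bd V'$ is bounded.

In this case there is a locally finite sequence of disjoint balls in $U$
centered on $\bd V$. The $i$-th ball contains the support of a field $X_i$
whose flow does not preserve $V$. By Remark~\ref{r_rich}\,(3) we get germs
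$g_J\in G$ $(J\subset\w)$ with $\supp g_J\le u$, and with $g_Jv\ne v$ for
infinite $J$. Almost disjoint sets $J$ give disjoint supports, and the sets
$N\setminus L_k$ $(k\in\w)$ have only countably many components in all. So
there is an infinite $J$ such that $f=\Phi(g_J)$ satisfies:
\begin{itemize}
\item[$(\ast)$] $[Q]\not\le\supp f$ for each unbounded component $Q$ of each
$N\setminus L_k$.
\end{itemize}
Replacing $f$ by $f^{-1}$ if necessary, we have $f[V']\not\le[V']$.

Let $W_0$ be a cobounded open set which misses $U'\cap\bd V'$, on which $f$ is
defined, and such that $f=\id$ on $W_0\setminus U'$. Choose
$W=N\setminus L_k$ with $W\cup f(W)\subset W_0$. Then $f(U'\cap W)\subset U'$,
and
$$P=\{x\in V'\cap W:f(x)\notin V'\}$$
is an unbounded clopen subset of $U'\cap W$.

We claim that $P$ is closed in $W$. Suppose $p\in W\cap\bd P$, so that
$p\notin U'$. Define $f'$ to be $f$ on $P$ and the identity on $W\setminus P$.
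This map is continuous, its image misses $P$, and each $q\in W\setminus U'$ is
its own only preimage. Take a small closed coordinate ball $B$ about $p$.
The degree of $f'|_B$ over $q$ is constant for $q$ near $p$. Since $U'$ is
regular open, there are such points $q$ outside $\cl U'$, and over them the
degree is $1$. Therefore $f'(B)$ is a neighborhood of $p$ and meets $P$.
This contradiction proves the claim.

Thus $P$ is a union of components of $W$. Since $N$ has no compact component,
the bounded components of $W$ have a bounded union. So $P$ contains an
unbounded component. As $f$ moves each point of $P$, this contradicts $(\ast)$.
\end{proof}

\subsection{Gradient flows}

A set $A$ is {\em wandering} for $T$ if $T^k(A)\cap A=\emptyset$ for all
$k\ge1$.

\begin{lemma}\label{l_flow}
\begin{enumerate}
\item For each locally finite sequence $(A_j)$ of non-empty open sets in $M$,
there are an escaping $T$ with germ in $G$ and pairwise disjoint sets
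$Z_j\in\RR(M)^T$ such that $Z_j\cap A_j\ne\emptyset$ for all $j$.
\item There are escaping $T$ and $T'$ with germs in $G$ such that each point of
$M$ has a neighborhood which is wandering for $T$ or for $T'$.
\end{enumerate}
\end{lemma}

\begin{proof}
An open manifold carries a proper Morse function $f:M\to[0,\infty)$ without
local maxima \cite{Ph}. Choose a Riemannian metric and a locally finite
partition of unity $(\chi_i)$ with compact supports. For all sufficiently
small $t_i>0$, the field $X=\sum_it_i\chi_i\operatorname{grad}f$ is complete
and the germ of $T=\exp X$ lies in $G$.

Any such $T$ is escaping. Indeed, a bounded forward orbit converges to a
critical point, and the stable manifolds are countably many and have positive
codimension. So every non-empty invariant open set is unbounded, and
$\RR(M)^T\to\BB(M)^T$ is injective. If $T[V]=[V]$, choose $c$ so large that
$x\in V\Leftrightarrow T(x)\in V$ on $W=\{f>c\}$. Since $T(W)\subset W$, the
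open set $\bigcup_{k\ge0}T^{-k}(V\cap W)$ is invariant and agrees with $V$ on
$W$. Its regularization represents $[V]$, which gives surjectivity.

(1) Let $M_0$ be the set of non-critical points whose backward orbit converges
to a local minimum. It is open, dense, and independent of the $t_i$.
In each $A_j\cap M_0$ choose a non-degenerate compact arc of a gradient line.
These arcs form a locally finite family, so for small enough $t_i$ the flow of
$X$ needs time at least $1$ to traverse each of them. Measuring time from a
small level sphere about each local minimum, we obtain a continuous
$\tau:M_0\to\IR$ with $\tau(\exp(tX)x)=\tau(x)+t$. For disjoint open intervals
$I_j\subset(0,1)$, put $Z_j=\reg\tau^{-1}(I_j+\IZ)$.

(2) The wandering open sets $\{f<c<f\circ T\}$ $(c\in\IR)$ cover all
non-critical points. Construct $T'$ in the same way from $f\circ\varphi$,
where $\varphi$ is a diffeomorphism moving the discrete critical set off
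itself.
\end{proof}

\section{Reconstruction from rich groups}\label{s_lift}

\subsection{Lifting on unions of bricks}

By a {\em union of bricks} we mean a set $U\in\RR(M)$ whose components $A_j$
$(j\in\w)$ are bounded and form an infinite locally finite family.
The pieces of $[U]$ are then exactly the classes $[A_J]$, $J\subset\w$.

\begin{lemma}\label{l_label}
For every union of bricks $U=A_\w$, there are pairwise disjoint
$A_j'\in\RR(N)$ such that $\theta[A_J]=[A_J']$ for all $J\subset\w$.
\end{lemma}

\begin{proof}
Let $\theta[U]=[U']$. By Lemma~\ref{l_piece}, the pieces of $[U']$ are exactly
the classes $\theta[A_J]$. The sets $J$ for which $\theta[A_J]$ is represented
by a union of components of $U'\setminus L_k$ form a subalgebra of the power
set of $\w$. These subalgebras increase with $k$ and exhaust the power set.
By Theorem~\ref{t_Ko} we may replace $U'$ by some $U'\setminus L_k$ and assume
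that each $\theta[A_J]$ is represented by a union $V(J)$ of components of $U'$.

Each component $C$ of $U'$ is bounded. Otherwise $[C]=\theta[A_J]$ with $J$
infinite. If $I\subset J$ and both $I$ and $J\setminus I$ are infinite, then
$0<[V(I)]<[C]$. This is absurd, since $V(I)$ either contains or misses $C$.

Take $T$ and $(Z_j)$ from Lemma~\ref{l_flow}\,(1), and let $\psi_T$ be a
lifting on $\RR(M)^T$ given by Lemma~\ref{l_escape}. Put $D_j=A_j\cap Z_j$, so
that $D_J=D_\w\cap Z_J$. Choose a representative $D'\subset\psi_T(Z_\w)$ of
$\theta[D_\w]$ and put $D_j'=D'\cap\psi_T(Z_j)$. Then $D'_\w=D'$ and
\begin{equation}\label{e_D}
[D'_J]=\theta[D_J]\le\theta[A_J]\qquad(J\subset\w).
\end{equation}
An unbounded union of components of $U'$ represents $\theta[A_J]$ for some
infinite $J$. By \eqref{e_D} it meets $D'$ in an unbounded set.

Call the least $k$ with $E\subset L_k$ the {\em height} of a bounded set $E$.
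For each component $C$ of $U'$, choose $\ell(C)\in\w$ such that
$C\cap D'_{\ell(C)}$ has the same height as $C\cap D'$. By the preceding
paragraph, if a family $\mathcal S$ of components has unbounded union, then
$\bigcup_{C\in\mathcal S}C\cap D'_{\ell(C)}$ is also unbounded.

Let $A_j'$ be the union of the components $C$ with $\ell(C)=j$. Given $J$, let
$\mathcal S$ be the family of components contained in $A_J'$ but not in
$V(J)$. Then $\bigcup_{C\in\mathcal S}C\cap D'_{\ell(C)}$ lies in $D_J'-V(J)$,
which is bounded by \eqref{e_D}. Hence $\bigcup\mathcal S$ is bounded, that is,
$[A_J']\le\theta[A_J]$. The same inequality for $\w\setminus J$ gives
equality.
\end{proof}

\begin{lemma}\label{l_bricks}
Let $U=A_\w$ be a union of bricks. If there is an escaping $T$ with germ in
$G$ for which every $A_j$ is wandering, then $\theta$ has a lifting on $\RR(U)$.
\end{lemma}

\begin{proof}
Let $\psi_T$ be a lifting on $\RR(M)^T$, and take $(A_j')$ from
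Lemma~\ref{l_label}. Put $\sigma(V)=\bigvee_{k\in\IZ}T^k(V)$. Since $A_j$ is
wandering, $\sigma$ maps $\RR(A_j)$ isomorphically onto
$\{Z\in\RR(M)^T:Z\subset\sigma(A_j)\}$, with inverse $Z\mapsto Z\cap A_j$.
Define
$$\psi(V)=\bigvee_j\,A_j'\cap\psi_T\big(\sigma(V\cap A_j)\big)
\qquad(V\in\RR(U)).$$
This map preserves $\emptyset$, binary meets and all joins, and
$[\psi(V)]\le\theta[U]$. It suffices to prove $\theta[V]\le[\psi(V)]$ for all
$V$, since equality then follows by considering $U-V$.

If this fails, there is an unbounded $V_1\in\RR(V)$ with
$\theta[V_1]\wedge[\psi(V)]=0$. Infinitely many of the sets
$Y_j=\sigma(V_1\cap A_j)$ are non-empty. We choose pairwise disjoint
$Z_j\in\RR(M)^T$ with $Z_j\subset Y_j$, infinitely many of them non-empty,
as follows. Split one non-empty $Y_i$ into two non-empty invariant parts.
No non-empty $Y_j$ lies in both, so one part $Z_i$ satisfies
$Y_j-Z_i\ne\emptyset$ for infinitely many $j$. Repeat with the sets $Y_j-Z_i$
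$(j\ne i)$, and put $Z_j=\emptyset$ for the indices never used.

The set $V_2=\bigvee_jZ_j\cap A_j\subset V_1$ is unbounded, and
$V_2\cap A_J=V_2\cap Z_J$ for all $J$. Let
$E\subset A'_\w\cap\psi_T(Z_\w)$ represent $\theta[V_2]$. Then
\begin{equation}\label{e_E}
[E\cap A_J']=[E\cap\psi_T(Z_J)]\qquad(J\subset\w),
\end{equation}
and both sides vanish for finite $J$. Put $E_{ij}=E\cap A_i'\cap\psi_T(Z_j)$.
The join of all the $E_{ij}$ is the unbounded set $E$, while the join of the
$E_{jj}$ lies in the bounded set $E\cap\psi(V)$. Hence we can choose
inductively distinct indices $i_0,j_0,i_1,j_1,\dots$ with
$E_{i_kj_k}\not\subset L_k$. For $J=\{i_k:k\in\w\}$, the set
$E\cap A_J'\cap\psi_T(Z_{\w\setminus J})$ is unbounded, contrary to
\eqref{e_E}.
\end{proof}

\subsection{The global lifting}

\begin{proposition}\label{p_global}
There are cobounded sets $E\in\RR(M)$ and $E'\in\RR(N)$ and an isomorphism
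$\Psi:\RR(E)\to\RR(E')$ which is a lifting of $\theta$.
\end{proposition}

\begin{proof}
Let $n=\dim M$ and take $T,T'$ from Lemma~\ref{l_flow}\,(2). Triangulate $M$ so
finely that each simplex is wandering for $T$ or for $T'$. Color the
$n$-simplices with $n+2$ colors so that those with a common $(n-1)$-face get
different colors. Divide each color into two classes, wandering for $T$ and for
$T'$ respectively. The unions $U_1,\dots,U_p$ of the open $n$-simplices of the
classes are disjoint regular open sets with join $M$. Each of them is bounded
or is a union of bricks. So $\theta$ has a lifting $\psi_i$ on $\RR(U_i)$,
either the constant map $\emptyset$ or one given by Lemma~\ref{l_bricks}.
Choose a cobounded $W\in\RR(N)$ missing all $\psi_i(U_i)\cap\psi_j(U_j)$,
$i\ne j$. Then
$$\psi(V)=W\cap\bigvee_i\psi_i(V\cap U_i)$$
is a lifting of $\theta$ on $\RR(M)$.

By symmetry, $\theta^{-1}$ has a lifting $\psi'$ on $\RR(N)$.
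Lemma~\ref{l_unique} gives bounded sets $O\in\RR(M)$ and $O'\in\RR(N)$ such
that $\psi'\psi(V)-O=V-O$ and $\psi\psi'(V')-O'=V'-O'$ for all $V$ and $V'$.
Put
$$E=-(O\vee\psi'(O')),\qquad E'=\psi(E)-O',\qquad \Psi(V)=\psi(V)-O'.$$
The two identities show that $V'\mapsto\psi'(V')\cap E$ is inverse to $\Psi$.
\end{proof}

It remains to pass from sets to points. A faithful action of a group on a space
is {\em locally dense} if, for each open set $U$ and each $p\in U$, the closure
of the orbit of $p$ under the elements fixing all points outside $U$ is a
neighborhood of $p$.

\begin{theorem}[Rubin \cite{Ru1}, cf.\ \cite{BEM}]\label{t_Ru2}
Two locally dense actions of a group on locally compact Hausdorff spaces
without isolated points are conjugate by a homeomorphism.
\end{theorem}

\begin{proof}[\bf Proof of Theorem~\ref{thm_main}]
Take $\Psi$ from Proposition~\ref{p_global}. Both $\Psi$ and $\Psi^{-1}$
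preserve boundedness. For a field $X$ with compact support in $E$, let
$\Lambda(X)$ be the group of $t\in\IR$ such that the automorphism
$\Psi\exp(tX)\Psi^{-1}$ of $\RR(E')$ is induced by a homeomorphism of $E'$.
We claim that there is a compact $K\subset M$ such that $\Lambda(X)=\IR$
whenever the support of $X$ misses $K$.

Suppose not. Then we can choose fields $X_i$ with $\Lambda(X_i)\ne\IR$,
supported in bounded sets $O_i\in\RR(E)$, so that the closures of the $O_i$ are
disjoint and locally finite, and the same holds for the sets $O_i'=\Psi(O_i)$.
Choose $t_i\notin\Lambda(X_i)$ such that $g=\exp\sum_it_iX_i$ has its germ in
$G$, and let $f$ represent $\Phi(g)$. The maps $V\mapsto\Psi(g(V)\cap E)$ and
$V\mapsto\reg f(\Psi(V\cap E)\cap\operatorname{dom}f)$ are liftings of
$\theta g$. By Lemma~\ref{l_unique} there is a cobounded $W\in\RR(E')$ such
that
$$f(V')=\Psi g\Psi^{-1}(V')\qquad(V'\in\RR(W)).$$
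Take $i$ with $\cl O_i'\subset W$. Then $f(O_i')=O_i'$. Moreover, $f$ preserves
every regular open subset of $W-O'_\w$. So $f$ is the identity on this set, and
hence on $\bd O_i'$. Extending $f|_{O_i'}$ by the identity, we obtain a
homeomorphism of $E'$ which induces $\Psi\exp(t_iX_i)\Psi^{-1}$.
This contradicts $t_i\notin\Lambda(X_i)$ and proves the claim.

Apply the claim also to $\Psi^{-1}$, and shrink $E$ and $E'=\Psi(E)$ so that
they miss the two exceptional compact sets. Let $\Gamma$ be the group of
homeomorphisms $\gamma$ of $E$ such that $\Psi\gamma\Psi^{-1}$ is induced by a
homeomorphism $\gamma'$ of $E'$. It acts faithfully on $E$ and on $E'$. Each
action includes all flows of compactly supported vector fields, so it is
locally dense. By Theorem~\ref{t_Ru2} there is a homeomorphism $h:E\to E'$ with
$\gamma'=h\gamma h^{-1}$ for all $\gamma\in\Gamma$.

Both $h$ and $\Psi$ send $\var(\gamma)$ to $\var(\gamma')$, and these elements
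are dense in $\RR(E)$. Thus $h$ induces $\Psi$. In particular $h$ and $h^{-1}$
preserve boundedness, so $h$ defines a germ at infinity, and this germ induces
$\theta$. The germs $\Phi(g)$ and $hgh^{-1}$ act in the same way on $\BB(N)$,
so they are equal. Finally, a germ commuting with $G$ fixes the support of each
element of $G$, and is trivial by Proposition~\ref{p_theta}. This proves the
uniqueness of $h$.
\end{proof}

\begin{remark}\label{rem_CH}
Definition~\ref{d_rich} makes sense for $M=S^n\times\w$, and
$\prod_\w\Diff^0(S^n)/\bigoplus_\w\Diff^0(S^n)$ is a rich group of germs.
It is $\aleph_1$-saturated \cite{JO} and has cardinality $\mathfrak c$.
Under the Continuum Hypothesis it therefore has $2^{\mathfrak c}$
automorphisms, while there are only $\mathfrak c$ germs.
\end{remark}

\section{Groups of germs of diffeomorphisms}\label{s_appl}

\subsection{Germs at infinity}

Following Filipkiewicz \cite{Fil}, we derive the smoothness of the conjugacy
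from a theorem of Bochner and Montgomery.

\begin{theorem}[{\cite[Chapter V]{MZ}}]\label{t_BM}
Let $k\in\{1,2,\dots,\infty\}$. A continuous action of a Lie group on a
manifold by $C^k$-diffeomorphisms is jointly of class $C^k$.
\end{theorem}

\begin{proposition}\label{p_smooth}
Let $G\subset\GG(M)$ be rich, $s\in[1,\infty]$, and $h$ a germ at infinity from
$M$ to $N$. If $hGh^{-1}\subset\GG^s(N)$, then $h$ is the germ of a
$C^s$-diffeomorphism.
\end{proposition}

\begin{proof}
There is a compact $K$ such that $h$ is defined on $M\setminus K$ and
$h\exp(tX)h^{-1}$ is a $C^s$-diffeomorphism for all $t$ and all $X$ with
compact support in $M\setminus K$. Otherwise Remark~\ref{r_rich}\,(3), applied
to fields with disjoint supports, would give $g\in G$ with
$hgh^{-1}\notin\GG^s(N)$.

Given $p\notin K$, take a chart in $M\setminus K$ centered at $p$ and
containing the closure of $Q=(-1,1)^n$. Let $\chi\ge0$ be smooth and positive
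exactly on $(-1,1)$. The fields $\chi(x_i)\partial/\partial x_i$ define a simply
transitive action of $\IR^n$ on $Q$, and they extend to fields with compact
support in the chart. Use this action to identify $(Q,p)$ with $(\IR^n,0)$.
Then $\tau_t(y)=h(h^{-1}(y)+t)$ is a continuous action of $\IR^n$ on $h(Q)$ by
$C^s$-diffeomorphisms. By Theorem~\ref{t_BM}, the orbit map $t\mapsto h(t)$ is
of class $C^{\lfloor s\rfloor}$. It has constant rank and is a homeomorphism
onto an open set, so it is a $C^{\lfloor s\rfloor}$-diffeomorphism. This
settles the case of integral or infinite $s$.

For other $s$, take a small closed ball $B$ about $h(0)$ in a chart. For $t$
near $0$, the $C^s$-norm of $\tau_t|_B$ is finite and lower semicontinuous in
$t$. By Baire's theorem it is bounded on some open set. Let $\varphi\ge0$ be a
smooth function of integral $1$ with small support in this set. Then
$\int\varphi(t)\tau_t\,dt$ is of class $C^s$ on $B$. It equals
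$\tilde h\circ h^{-1}$, where $\tilde h(x)=\int\varphi(t)h(x+t)\,dt$ is a smooth
local diffeomorphism at $0$. Hence $h^{-1}$ is of class $C^s$ near $h(0)$,
and so is $h$ near $0$.
\end{proof}

\begin{proof}[\bf Proof of Theorems~\ref{thm_infinity} and \ref{thm_point}\,(1)]
Let $\Phi:G\to H$ be any of the isomorphisms in question. By
Remark~\ref{r_rich} and Theorem~\ref{thm_main}, it is the conjugation by a germ
at infinity $h$. In particular the dimensions agree. We may assume $r\le s$ and
$s\ge1$. By Proposition~\ref{p_smooth}, $h$ is the germ of a
$C^s$-diffeomorphism, so $G=h^{-1}Hh\subset\GG^s(M)$. If $r<s$, this inclusion
fails for an infinite product of sufficiently $C^r$-small diffeomorphisms which
are not of class $C^s$ and are supported in disjoint balls tending to infinity.
Thus $r=s$.
\end{proof}

\subsection{Germs at a point}

By Theorem~\ref{thm_main}, the automorphism group of $G^r_n$ is its normalizer
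in $G^0_n$. This proves Theorem~\ref{thm_point}\,(2) for $r=0$.

\begin{assumption}
In what follows $r\in\{1,2,\dots,\infty\}$ and $h\in G^0_n$ normalizes $G^r_n$.
We write $g^h=hgh^{-1}$, and define a homomorphism
$\rho:\GL_n(\IR)\to\GL_n(\IR)$ by $\rho(A)=D(A^h)(0)$.
\end{assumption}

Let $F\subset G^r_n$ be the group of germs whose $r$-jet at $0$ is that of the
identity. Put $T(x)=x/2$ and $P(x)=x/(1+x_1)$, so that $TPT^{-1}=P^2$.

\begin{lemma}\label{l_linear}
{\rm (1)} $F^h=F$. \ {\rm (2)} The map $\rho$ sends scalar matrices to scalar
matrices, $\rho(-I)=-I$, and $\rho(T)=\lambda I$ with $0<\lambda<1$.
\end{lemma}

\begin{proof}
(1) We show that $F$ is generated by the elements of $G^r_n$ which are the
identity on an open set accumulating at $0$. This description is invariant
under $h$. Such elements lie in $F$ by the continuity of derivatives.
Conversely, let $g=\id+u\in F$. Then $D^ku(x)=o(|x|^{q-k})$ for all integers
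$k\le q\le r$. Take a smooth periodic function $\chi_0$ which is $0$ on one
interval and $1$ on another, and put $\chi(x)=\chi_0(\log|x|)$. Since
$D^k\chi(x)=O(|x|^{-k})$, the germ $g_1=\id+\chi u$ lies in $F$. Now $g_1$ is
the identity where $\chi=0$, and $g_1^{-1}g$ is the identity where $\chi=1$.

(2) A $C^1$-germ $g$ of finite order $m$ with $Dg(0)=I$ is trivial, because
$\varphi=\frac1m\sum_{i<m}g^i$ is invertible and $\varphi g=\varphi$. Hence
$\rho$ is injective on the group $\Sigma$ of signed permutation matrices.
In a suitable basis, the image of the diagonal subgroup $\{\pm1\}^n$ is again
this subgroup. The images of the permutation matrices normalize it and act
faithfully on it, so they realize all permutations of the axes. Thus only
scalars commute with $\rho(\Sigma)$. This gives the first two assertions.

We have $\lambda>0$ since $T$ is the square of a scalar, and $\lambda\le1$
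since the orbits of $T^h$ converge to $0$. If $r=1$, then $\lambda\ne1$ by (1).
Suppose $r\ge2$ and $\lambda=1$. The commutator of a germ with trivial $1$-jet
and a germ with trivial $k$-jet has trivial $(k+1)$-jet, for $0\le k<r$. Since
$P^h=T^hP^h(T^h)^{-1}(P^h)^{-1}$, induction gives $P^h\in F$. But $P\notin F$,
contrary to (1).
\end{proof}

If $\rho$ is continuous, it follows that $\rho(tI)=t^{[\beta]}I$ for some
$\beta>0$.

\begin{lemma}\label{l_equiv}
Suppose $\rho$ is continuous, and $L$ is a continuous self-map of
$\IR^n\setminus\{0\}$ with $L(Ax)=\rho(A)L(x)$ for all $A$ and $x$. Then the
vectors $v_i=L(e_i)$ form a basis and $L(x)=\sum_ix_i^{[\beta]}v_i$.
If $n\ge2$, then $\beta=1$.
\end{lemma}

\begin{proof}
For $A=\operatorname{diag}(x_1,\dots,x_n)$ we have
$\rho(A)v_i=L(x_ie_i)=x_i^{[\beta]}v_i$. So the $v_i$ are independent. Writing
$L(1,\dots,1)=\sum_ic_iv_i$, we get $L(x)=\sum_ic_ix_i^{[\beta]}v_i$, first when
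all $x_i\ne0$ and then everywhere by continuity. Taking $x=e_i$ gives $c_i=1$.
If $n\ge2$, choose $A$ with $Ae_1=e_1$ and $Ae_2=e_1+e_2$. Then
$$2^\beta v_1+v_2=L(A(e_1+e_2))=\rho(A)(v_1+v_2)=L(e_1)+L(e_1+e_2)=2v_1+v_2,$$
so $\beta=1$.
\end{proof}

\begin{proof}[\bf Proof of Theorem~\ref{thm_point}\,(2)]
Let $r\ge2$. By Sternberg's theorem \cite{St}, a $C^r$-germ with derivative
$\lambda I$, $0<\lambda<1$, is conjugate to $\lambda I$ in $G^r_n$. After
composing $h$ with an element of $G^r_n$, we may thus assume
$h(x/2)=\lambda h(x)$. This equation extends $h$ to a homeomorphism of $\IR^n$.
A $C^1$-germ commuting with $\lambda I$ is linear, so $h(Ax)=\rho(A)h(x)$ for
all $A$ and $x$. In particular $\rho$ is continuous, and Lemma~\ref{l_equiv}
applies to $h$. If $n\ge2$, then $h$ is linear.

If $n=1$, we may assume $h(x)=x^{[\beta]}$. For $y>0$,
$$P^h(y)=y(1+y^{1/\beta})^{-\beta}=y-\beta y^{1+1/\beta}+o(y^{1+1/\beta}).$$
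As $P^h$ is of class $C^2$, we get $\beta\le1$. The same argument for $h^{-1}$
gives $\beta\ge1$. In all cases $h\in G^r_n$.
\end{proof}

\subsection{Germs of class $C^1$}

The Baire category step in the last proof is the usual argument for Karamata's
uniform convergence theorem (cf.\ \cite{BGT}).

\begin{proof}[\bf Proof of Theorem~\ref{thm_point}\,(3)]
A germ $g\in G^0_n$ which is of class $C^1$ away from $0$ belongs to $G^1_n$ if
and only if the maps $g_{(t)}(x)=g(tx)/t$ converge to an element $A$ of
$\GL_n(\IR)$, in the $C^1$-sense on compact subsets of $\IR^n\setminus\{0\}$.
Let $g\in G^1_n$ and $k\in\VV_n$, and put $a=a(t)=|k(te_1)|$. If $k_t\to L$,
then $k_t^{-1}\to L^{-1}$ in the same sense, and
$$(kgk^{-1})_{(a)}=k_t\,g_{(t)}\,k_t^{-1}\to LAL^{-1},\qquad
(k^{-1}gk)_{(t)}=k_t^{-1}g_{(a)}\,k_t\to L^{-1}AL.$$
Both limits are linear, and $a(t)$ is continuous, positive and tends to $0$.
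Hence every element of $\VV_n$ normalizes $G^1_n$.

Conversely, let $h$ normalize $G^1_n$. By Proposition~\ref{p_smooth}, $h$ is a
$C^1$-diffeomorphism away from $0$. By Lemma~\ref{l_linear}\,(1), $\rho$ is an
automorphism of $\GL_n(\IR)=G^1_n/F$. For small $x\ne0$ put
$$c(A,x)=D(A^h)(h(x))=Dh(Ax)\,A\,Dh(x)^{-1}.$$
This function is continuous, $c(AB,x)=c(A,Bx)c(B,x)$, and $c(A,x)\to\rho(A)$ as
$x\to0$. So $\rho$ is Borel, and therefore continuous.

The convergence is uniform for $A$ in compact sets. Indeed, fix a compact
neighborhood $\Omega$ of $I$ and let $\varepsilon>0$. By Baire's theorem there
are a non-empty open $O\subset\Omega$ and $\delta>0$ with
$\|c(B,x)-\rho(B)\|\le\varepsilon$ for $B\in O$ and $|x|<\delta$. Let
$A_k\to A$ and $x_k\to0$. Take $B\in O$ and put $C=B^{-1}A$. Since
$c(A_k,x_k)=c(A_kC^{-1},Cx_k)\,c(C,x_k)$, we have
$$\limsup_k\|c(A_k,x_k)-\rho(A)\|\le\varepsilon\|\rho(C)\|,$$
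and $\|\rho(C)\|$ is bounded independently of $\varepsilon$.

Put $v_t=h_t(e_1)$, a unit vector. Integrating $D(A^h)$ along rays, we obtain
$$h_t(Ae_1)=\rho(A)v_t+o(1)\qquad(t\downarrow0),$$
uniformly for $A$ in compact sets. So each limit point of $v_t$ is fixed by the
$\rho$-image of the stabilizer of $e_1$. This image has dimension $n^2-n$ and
thus fixes at most a line. The set of limit points is connected, so $v_t$
converges to a vector $v$. Hence $h_t$ converges locally uniformly on
$\IR^n\setminus\{0\}$ to the map $L$ given by $L(Ae_1)=\rho(A)v$. By
Lemma~\ref{l_equiv}, $L$ has the form required in the definition of $\VV_n$.

For the derivatives, put $M_t=Dh_t(e_1)$ and $\mu_t=\max\{1,\|M_t\|\}$. Then
$$Dh_t(Ae_1)=c(A,te_1)\,M_t\,A^{-1}.$$
Any sequence $t\downarrow0$ has a subsequence along which $M_t/\mu_t\to M_0$
and $1/\mu_t\to b$. Along it, $h_t/\mu_t\to bL$ and the derivatives converge
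locally uniformly. Hence $M_0=b\,DL(e_1)$. If $b=0$, then $M_0=0$ and also
$\|M_0\|=1$, which is absurd. So $b>0$, and $h_t\to L$ in the $C^1$-sense along
the subsequence. It follows that $h\in\VV_n$.

Finally, the germs $k_a(x)=(\log(1/|x|))^a\,x$ $(a\in\IR)$ belong to $\VV_n$,
with $L=I$. For $a\ne b$, the ratio $|k_ak_b^{-1}(y)|/|y|$ tends to $0$ or to
$\infty$ as $y\to0$. So these germs lie in distinct cosets of $G^1_n$. Since
there are only continuum many germs, the proof is complete.
\end{proof}

\end{document}
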